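\documentclass[12pt]{amsart}
\usepackage[a4paper,left=2.2cm,right=2.2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\FK}{\mathcal{FK}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aone}{\mathbb A^1}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The Fomin--Kirillov algebra on six letters]{On the Fomin--Kirillov algebra on six letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
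We determine the kernel of the canonical map from the Fomin--Kirillov algebra $\FK_6$ to its Nichols algebra. It has one minimal generator in each degree $2k$, where $k>1$ is coprime to $30$, one in each positive degree divisible by $60$, and no others. The generators can be chosen central, and they generate a polynomial Hopf subalgebra over which $\FK_6$ is free. The first of them is Zhang's primitive element of degree $14$. As a consequence, $\FK_n$ is Noetherian only for $n\leq5$. The proof uses $E_8$-bundles with icosahedral symmetry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
We work over $\CC$. The Fomin--Kirillov algebra $\FK_n$ \cite{FK99} has generators $x_{ij}=-x_{ji}$, $1\leq i\neq j\leq n$, and relations
\[
x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0
\]
for distinct $i,j,k,l$. Let $\Sym_n$ permute the indices, and give $x_{ij}$ degree $1$ and group degree $(ij)$. With the $x_{ij}$ primitive, $\FK_n$ becomes a graded Hopf algebra in Yetter--Drinfeld modules over $\Sym_n$. It is the quadratic cover of the Nichols algebra $\mathcal B(V_n)$ of the span $V_n$ of its generators \cite{MS00}. The projection
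\[
\pi_n:\FK_n\longrightarrow\mathcal B(V_n)
\]
is an isomorphism of finite-dimensional algebras when $n\leq5$ \cite{MS00,GGI11}.

Let $\mathcal C_5\subseteq\FK_6$ be the subalgebra generated by $x_{16},\dots,x_{56}$. By \cite{FP00}, multiplication $\mathcal C_5\otimes\FK_5\to\FK_6$ is bijective. We write $(\mathcal C_5)_{d,e}$ for the part of degree $d$ and group degree $e$, and $H_A(t)$ for the Hilbert series of a graded algebra $A$.

\subsection{Main results}
Zhang \cite{Zha26} found by computer a nonzero $\Sym_5$-invariant primitive element in $(\mathcal C_5)_{14,e}$. It generates a polynomial subalgebra and shows that $\ker\pi_6\neq0$. We describe the whole kernel. Put
\begin{align*}
\mathcal R&=\{2k: k>1,\ \gcd(k,30)=1\}\cup\{60j:j\geq1\}\\
&=\{14,22,26,34,38,46,58,60,62,74,\dots\}.
\end{align*}

\begin{theorem}\label{thm:main1}
There are elements $p_d\in(\mathcal C_5)_{d,e}$, one for each $d\in\mathcal R$, with the following properties.
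\begin{enumerate}
\item They are central in $\FK_6$, $\Sym_6$-invariant and algebraically independent. They generate a Hopf subalgebra $\mathcal Z$, and $\FK_6$ is a free $\mathcal Z$-module.
\item They form a minimal generating set of the ideal $\ker\pi_6$, and
\begin{equation}\label{eq:hilb}
H_{\FK_6}(t)=H_{\mathcal B(V_6)}(t)\prod_{d\in\mathcal R}\frac1{1-t^d}.
\end{equation}
\item The primitive elements of $\FK_6$ of degree $d>1$ lie in $\mathcal Z$ and form a space of dimension at most one. This space is zero for $d\notin\mathcal R$, and nonzero for $d=14,22,26,34,38,46,58,62$.
\end{enumerate}
\end{theorem}

Thus we obtain the number of minimal relations of $\mathcal B(V_6)$ in every degree. Zhang's element is a multiple of $p_{14}$, so it is central and $\Sym_6$-invariant.

\begin{theorem}\label{thm:main2}
For $n\geq6$, the algebra $\FK_n$ contains a polynomial algebra in infinitely many variables and has an infinite strictly ascending chain of two-sided ideals. Hence $\FK_n$ is Noetherian if and only if $n\leq5$.
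\end{theorem}

The closest earlier results are Zhang's and the theorem of Andruskiewitsch et al.\ \cite{AAHLRV26} that $\mathcal B(V_n)$ is infinite-dimensional for $n\geq6$. Our proof uses neither. We do not compute the coproduct of $\mathcal Z$, and so we leave open whether $p_d$ can be chosen primitive for $d=60$ and for $d>62$.

Our starting point is the theorem of Kapranov and Schechtman \cite{KS20}, which expresses the relations of a Nichols algebra through intersection cohomology. Its connection with Hurwitz spaces goes back to \cite{ETW17}. Covers of degree at most five are parametrised by prehomogeneous vector spaces \cite{WY92,Bha08}. In degree six we use instead Borovik's subgroup $\mathrm{Alt}_5\times\Sym_6$ of $E_8$, which gives a smooth partial compactification of the Hurwitz space. Its largest fibres produce the relations of degree $2k$. Its boundary produces those of degree $60j$, and is controlled by the affine Gindikin--Karpelevich formula \cite{BFK12,BGKP14}.

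\section{Icosahedral bundles}

In this section we construct the moduli space and describe its fibres as spaces of rational curves in an affine Grassmannian.

\subsection{The Borovik subgroup}
Let $\Gamma\subset\mathrm{PGL}_2$ be the icosahedral group and $\widetilde\Gamma\subset\mathrm{SL}_2$ its double cover. For $r=2,3,5$, fix a point $y_r\in\PP^1$ whose stabiliser $\langle\sigma_r\rangle$ has order $r$. For an equivariant vector bundle $\mathcal F$, put $\chi(\mathcal F)=\dim H^0(\mathcal F)^\Gamma-\dim H^1(\mathcal F)^\Gamma$. By equivariant Riemann--Roch, $\chi(\mathcal F)-\frac1{60}\deg\mathcal F$ depends only on the isotropy representations, and
\begin{equation}\label{eq:RR}
\chi(\mathcal F)+\chi(\mathcal F^*)=\sum_{r=2,3,5}\dim(\mathcal F_{y_r})^{\sigma_r}-\operatorname{rk}\mathcal F.
\end{equation}

Let $G$ be the simple group of type $E_8$, with Lie algebra $\g$ and maximal torus $T$. We identify roots with coroots and use Bourbaki's numbering. The highest root is $\theta=\varpi_8=\sum c_j\alpha_j$, where $(c_j)=(2,3,4,6,5,4,3,2)$. By a theorem of Borovik (see \cite{CG93,FG98}), there is an embedding $\Gamma\subset G$ with centraliser $S\cong\Sym_6$ and normaliser $(\Gamma\times S).2$. In particular $\g^\Gamma=0$, and the normaliser induces the outer automorphism of $\Gamma$.

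Applying \eqref{eq:RR} to $\g\otimes\OO$ gives $\sum_r\dim\g^{\sigma_r}=248=120+80+48$. These are the least possible dimensions for elements of orders $2,3,5$, so the centralisers $G^{\sigma_r}$ have types $D_8$, $A_8$, $2A_4$. The nontrivial eigenspaces of $\sigma_r$ in $\g$ are minuscule $G^{\sigma_r}$-modules. The regular nilpotent elements of these three groups are distinguished in $\g$, of types $E_8(a_4)$, $E_8(a_6)$, $E_8(a_7)$ \cite{Som98}. Accordingly, the half-sums $\rho_r$ of their positive roots have dominant conjugates
\[
\rho_2^+=\varpi_1+\varpi_4+\varpi_6+\varpi_8,\qquad \rho_3^+=\varpi_4+\varpi_7,\qquad \rho_5^+=\varpi_5.
\]
Our estimates are governed by the root
\[
\kappa=\rho-\rho_2^+-\rho_3^+-\rho_5^+=2\alpha_1+3\alpha_2+4\alpha_3+5\alpha_4+4\alpha_5+3\alpha_6+2\alpha_7+\alpha_8.
\]

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item For $g\in S$, the group $G^g$ is semisimple. The standard module of a factor of type $A$ is irreducible under $\widetilde\Gamma$. If $G^g$ has type $D_8$, its standard module is a multiplicity-free $\Gamma$-module.
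\item An involution $\iota\in S$ has centraliser of type $A_1E_7$ if and only if it is odd. Let $A_\iota\cong\mathrm{SL}_2$ be the first factor and $\PP_\iota$ its flag variety. Then $C_S(\iota)$ centralises $A_\iota$. If $\iota\neq\iota'$ are commuting odd involutions, then $A_\iota$ and $A_{\iota'}$ commute.
\item There is a $\Gamma$-equivariant isomorphism $\PP^1\to\PP_\iota$ for exactly one of the two classes of odd involutions.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\Gamma\subset G^g$ and $\g^\Gamma=0$; recall that the faithful irreducible $\widetilde\Gamma$-modules are symplectic. If $G^\iota$ has type $D_8$, then (1) shows that $C_S(\iota)$ is a $2$-group. Odd involutions have centralisers of order $48$, so they have type $A_1E_7$. The group $\Gamma$ acts faithfully on $\PP_\iota$ and has trivial centraliser in $\mathrm{PGL}_2$, so $C_S(\iota)$ centralises $A_\iota$. Hence the root subgroup $A_\iota$ lies in $G^{\iota'}$, and therefore in one of its two factors. Since its centre is $\langle\iota\rangle$, this factor is $E_7$. It follows also that the even involution $\iota\iota'$ has type $D_8$. Finally, the normaliser of $\Gamma$ exchanges the two faithful actions of $\Gamma$ on a projective line, which gives (3).
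\end{proof}

We identify $S$ with $\Sym_6$ so that the class in (3) consists of the transpositions.

\subsection{Affine Grassmannians}
Let $\Gr$ be the affine Grassmannian of $G$, with Schubert cells $\Gr^\lambda$. Degrees of curves are measured by the ample generator $\OO(1)$. Since $\sum_{\alpha>0}(\alpha,\lambda)\alpha=30\lambda$, we have $\det T\Gr^\lambda\cong\OO(30)$.

Let $g\in S$ have order $N$. The $S$-torsor on $\operatorname{Spec}\CC((z))$ with monodromy $g$ induces a $G$-bundle. Let $\Gr_g$ be the space of its extensions to $\operatorname{Spec}\CC[[z]]$. This is a copy of $\Gr$, on which $\Gamma$ acts because it commutes with $S$. Pullback along $z=w^N$ is an equivariant embedding $\Gr_g\to\Gr_e=\Gr$ which multiplies degrees by $N$. Let $\Gr_g^\lambda$ be the preimage of $\Gr^{N\lambda}$; its points have \emph{type} $\lambda$.

If $\Gr_g^\lambda$ is nonempty, then after conjugation $g=\exp(2\pi i\lambda)$. Write $\g=\bigoplus\g_a$ for the grading by $\lambda$, and $P_\lambda$ for the parabolic subgroup with weights $a\geq0$. Taking fixed points of the Galois group in $\Gr^{N\lambda}$ shows that $\Gr_g^\lambda$ is an affine bundle over $G^g/(G^g\cap P_\lambda)$. Its tangent bundle is filtered by the homogeneous bundles $\g_{-a}$, $a>0$, where $\g_{-a}$ occurs $\lfloor a\rfloor$ times.

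\begin{lemma}\label{lem:fixed}
The fixed locus of $\sigma_r$ in $\Gr^\mu$ has dimension at most $2(\rho_r^+,\mu)$. At a fixed point, the tangent space of $\Gr^\mu$ has a $\sigma_r$-invariant symplectic form.
\end{lemma}

\begin{proof}
The fixed points in $\Gr$ are the points of the affine Grassmannian of $G^{\sigma_r}$. So we may take $\sigma_r\in T$ and the point $z^{\mu'}$, with $\mu'$ conjugate to $\mu$. The $\zeta$-eigenspace in the tangent space has dimension $n_\zeta=\sum_{\alpha(\sigma_r)=\zeta}\max(0,(\alpha,\mu'))$. Thus $n_1$ is even and at most $2(\rho_r^+,\mu)$. Moreover $n_\zeta-n_{\zeta^{-1}}=\sum_{\alpha(\sigma_r)=\zeta}(\alpha,\mu')=0$, as $G^{\sigma_r}$ is semisimple. Since $\dim\Gr^\mu=2(\rho,\mu)$ is even, the form exists.
\end{proof}

\subsection{The moduli space}
Let $\mathfrak M$ be the stack of $\Gamma$-equivariant maps $C\to\PP^1$ of degree one, where $C$ is a connected nodal curve of genus zero and the stabiliser of each node acts on the two branches by inverse characters. Thus $C$ is $\PP^1$ with trees of rational curves attached along finitely many orbits. The stack $\mathfrak M$ is smooth of dimension zero. The complement of its open point $C=\PP^1$ is a normal crossing divisor, with one branch for each orbit of nodes.

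Let $E_0$ be the trivial $G$-bundle on $C$, made equivariant by $\Gamma\subset G$. It has automorphism group $S$, and it is rigid because $H^*(C,\ad E_0)^\Gamma=0$. Let $\Sigma$ be the projective $z$-line with an orbifold point of order $60$ at $\infty$. Consider an equivariant $G$-bundle $E$ on $\Sigma\times C$ with a \emph{framing} $E|_\infty\cong E_0$. The complex $R\Gamma(C,\ad E)^\Gamma$ on $\Sigma$ is acyclic near $\infty$, so its determinant defines an effective divisor $D(E)=\sum m_iz_i$ on $\Aone$.

Away from $D(E)$, the bundle $E$ amounts to a framed $S$-torsor. If $g_i$ is the monodromy at $z_i$, then extending $E$ across $z_i$ amounts to giving an equivariant map $f_i:C\to\Gr_{g_i}$. Call $E$ \emph{stable} if every component of a tree on which all $f_i$ are constant has at least three nodes. Let $\overline X_m$ be the stack of stable framed pairs $(C,E)$ with $\deg D(E)=m$. It is algebraic and locally of finite type by \cite{HR19}, and has finite automorphism groups. Let $X_m$ be the open locus $C=\PP^1$, and let
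\[
\varphi:X_m\longrightarrow\Sym^m\Aone,\qquad E\longmapsto D(E).
\]
The group $S$ acts by changing the framing.

\begin{lemma}\label{lem:smooth}
The map $\overline X_m\to\mathfrak M$ is smooth of relative dimension $m$, and $m_i=\deg f_i$.
\end{lemma}

\begin{proof}
The complex $R\Gamma(C,\ad E)^\Gamma$ is a torsion sheaf of length $m$ placed in degree one. So $H^*(\Sigma\times C,\ad E)^\Gamma$ has dimension $m$ and is concentrated in degree one, which proves the first claim.

Pullback along $z=w^N$ multiplies both $m_i$ and $\deg f_i$ by $N$, so assume $g_i=e$ and $z_i=0$. For large $b$, the quotient $\mathcal F$ of $z^{-b}\g[[z]]\otimes\OO_C$ by the lattice $\ad E$ is a vector bundle of degree $60\deg f_i$, and $m_i=\chi(\mathcal F)$. Since the groups $G^{\sigma_r}$ are semisimple, $\mathcal F$ has the same isotropy representations as the constant bundle $z^{-b}\g[[z]]/\g[[z]]$, for which $\chi=0$. Riemann--Roch on $C$ gives $m_i=\deg f_i$.
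\end{proof}

Let $F_{m,g}$ be the space of equivariant maps $\PP^1\to\Gr_g$ of degree $m$. Then
\begin{equation}\label{eq:fibre}
\varphi^{-1}\Big(\sum m_iz_i\Big)=\coprod\ \prod_iF_{m_i,g_i},
\end{equation}
where the union is over the framed $S$-torsors on the complement of the points $z_i$.

\section{Dimension analysis}

We show that $\dim F_{m,g}\leq m/2-1$ for $m\geq2$, and find the cases of equality for $m\geq3$. The \emph{type} of an irreducible subvariety $W\subseteq F_{m,g}$ is the type of $f(y)$ for general $f\in W$ and $y\in\PP^1$.

\subsection{The identity component}

\begin{proposition}\label{prop:untwisted}
If $W\subseteq F_{m,e}$ is irreducible of type $\lambda$, then $\dim W\leq m/2-(\kappa,\lambda)$. The inequality is strict if $\lambda$ is fundamental and no member of $W$ has its image in $\Gr^\lambda$.
\end{proposition}

\begin{proof}
Put $n=2(\rho,\lambda)$. Choose a $G[[z]]$-equivariant projective resolution $Y\to\overline{\Gr^\lambda}$ which is an isomorphism over $\Gr^\lambda$, with complement a simple normal crossing divisor.

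Near a $T$-fixed point of $\Gr^\mu$, the variety $\overline{\Gr^\lambda}$ is $T$-equivariantly the product of the tangent space of $\Gr^\mu$ and a transversal slice. The slice has symplectic singularities, with a $T$-invariant form \cite[Theorem~2.7]{KWWY14}. Hence every point of $\overline{\Gr^\lambda}$ has a neighbourhood whose smooth locus carries a symplectic form $\Omega$ extending regularly to $Y$. By Lemma~\ref{lem:fixed}, we can take $\Omega$ to be $\sigma_r$-invariant if the point is fixed by $\sigma_r$. By \cite[Lemma~2.9]{Kal06}, the restriction of $\Omega$ to a smooth subvariety of $Y$ is generically pulled back from its image in $\overline{\Gr^\lambda}$. Its rank is therefore at most the dimension of that image.

After shrinking $W$, its members lift to a family of maps $\tilde f:\PP^1\to Y$, and the set of exceptional divisors through $\tilde f(y_r)$ is constant. Fix $f\in W$. Let $\mathcal T\subseteq\tilde f^*TY$ consist of the sections which, at each point with nontrivial stabiliser, are tangent to all exceptional divisors through its image. The vector fields from $\g[[z]]$ generate $\mathcal T$ generically, so $H^1(\mathcal T)=0$. If $\mathcal T^\Gamma$ is the bundle of invariant sections on $\PP^1/\Gamma$, then
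\[
\dim W\leq\dim H^0(\mathcal T)^\Gamma=n+\deg\mathcal T^\Gamma.
\]

The isomorphism $\det T\Gr^\lambda\cong\OO(30)$ gives a rational map from the pullback of $\det\mathcal T^\Gamma$ to $f^*\OO(30)$. Since $\overline{\Gr^\lambda}$ is normal with boundary of codimension at least two, $\Omega^{n/2}$ is a local generator of $\OO(-30)$. So the map is locally the Pfaffian of $(\Omega(v_i,v_j))$, for a local basis $(v_i)$ of $\mathcal T^\Gamma$. In particular it is regular.

Let $\xi$ be a linearising coordinate at $y_r$. There the entries of the matrix are power series in $\xi^r$. The vectors $v_i(y_r)$ are tangent to the intersection of $Y^{\sigma_r}$ with the exceptional divisors through $\tilde f(y_r)$. This intersection is smooth, and its image has dimension $d_r\leq2(\rho_r^+,\lambda)$ by Lemma~\ref{lem:fixed}. So the matrix has rank at most $d_r$ at $\xi=0$, and the Pfaffian vanishes to order at least $r(n-d_r)/2$. The orbit of $y_r$ has $60/r$ points. Comparing degrees gives
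\[
60\deg\mathcal T^\Gamma\leq30m-30\sum_r(n-d_r),
\qquad\text{so}\qquad
\dim W\leq\frac m2-\frac12\Big(n-\sum_rd_r\Big).
\]
This proves the inequality.

Suppose that $\lambda$ is fundamental and $\mu<\lambda$ is dominant. Fundamental weights of type $A$ are minuscule, so the support of $\lambda-\mu$ contains $\alpha_2,\alpha_3,\alpha_4,\alpha_5$. Thus $(\rho_r^+,\mu)<(\rho_r^+,\lambda)$ for each $r$, and the boundary has codimension at least $8$. If some $f(y_r)$ lies in the boundary, then $d_r<2(\rho_r^+,\lambda)$. Also, $\Omega$ has rank at most $n-8$ on each exceptional divisor, so it is degenerate along it. Hence if $f$ meets the boundary at a point with trivial stabiliser, the Pfaffian has an extra zero. In both cases the inequality is strict.
\end{proof}

Suppose that $f\in F_{m,e}$ has its image in $\Gr^\lambda$. Its projection to $G/P_\lambda$ turns the $\g_a$ into equivariant bundles on $\PP^1$. Put
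\[
\tau_a=-\chi(\g_a),\qquad s_a=\tau_a+\tau_{-a}.
\]
These bundles are the graded pieces of a filtration of $\g\otimes\OO$, so $\sum_a\tau_a=0$.

\begin{lemma}\label{lem:num}
We have $m=\sum_aa\tau_a$ and $\sum_{a>0}a^2s_a=2(\lambda,\lambda)$. The space of equivariant maps to $\Gr^\lambda$ is smooth at $f$, of dimension $\frac12(m-\sum_{a>0}as_a)$. In particular $\sum_{a>0}as_a\geq2(\kappa,\lambda)$.
\end{lemma}

\begin{proof}
The bundle $\mathcal T=f^*T\Gr^\lambda$ is globally generated, so the space is smooth of dimension $\chi(\mathcal T)=-\sum_{a>0}a\tau_{-a}$. It has degree $30m$ and self-dual isotropy representations, so $m=\chi(\mathcal T)-\chi(\mathcal T^*)=\sum a\tau_a$. By \eqref{eq:RR},
\begin{equation}\label{eq:sa}
s_a=\operatorname{rk}\g_a-\sum_r\dim(\g_{a,y_r})^{\sigma_r}.
\end{equation}
The Coxeter numbers of $E_8,D_8,A_8,A_4$ now give $\sum_{a>0}a^2s_a=(30-14-9-5)(\lambda,\lambda)$. The last claim follows from Proposition~\ref{prop:untwisted}.
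\end{proof}

\subsection{Arbitrary monodromy}

\begin{proposition}\label{prop:twisted}
Let $g$ have order $N$, and let $W\subseteq F_{m,g}$ be irreducible of type $\lambda$. Then $\dim W\leq m/2-(\kappa,\lambda)$. The inequality is strict if $N\lambda$ is fundamental and no member of $W$ has its image in $\Gr_g^\lambda$.
\end{proposition}

\begin{proof}
Pull back the torsor with monodromy $g$ along $z=w^N-\varepsilon^N$. The extensions of the induced $G$-bundle form a Beilinson--Drinfeld Grassmannian over the $\varepsilon$-line. Its fibre is $(\Gr_g)^N$ for $\varepsilon\neq0$, and $\Gr$ for $\varepsilon=0$. A limit of points of types $(\mu_1,\dots,\mu_N)$ has type at most $\sum\mu_i$. Indeed, type at most $\mu$ means that in the representation of highest weight $\eta$, regular sections have poles of order at most $(\eta,\mu)$ in the multivalued flat frame, and these bounds add in the limit.

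Take the closure of $W^N\times\mathbb G_m$ in the relative space of equivariant maps. Its fibre at $0$ has pure dimension $N\dim W$. It contains the pullback along $z=w^N$ of a general $f\in W$, as the limit of $(f,\dots,f)$. A component $W'\subseteq F_{Nm,e}$ through this point has type $N\lambda$. If every member of $W$ takes a value of type less than $\lambda$, then by properness of $\PP^1$ every member of $W'$ takes a value of type less than $N\lambda$. Now apply Proposition~\ref{prop:untwisted} to $W'$.
\end{proof}

In particular $(\kappa,\lambda)\leq m/2$, so each $F_{m,g}$ is of finite type.

\begin{proposition}\label{prop:class}
The space $F_{1,g}$ is a point if $g$ is a transposition, and is empty otherwise. The spaces $F_{2,g}$ are finite. If $m\geq3$ and $W\subseteq F_{m,g}$ is irreducible with $\dim W\geq m/2-1$, then
\[
g=e,\qquad m=2k,\quad \gcd(k,30)=1,\qquad \dim W=k-1,
\]
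and the general member of $W$ has its image in $\Gr^\theta$.
\end{proposition}

\begin{proof}
Let $m\geq1$, and let $W\subseteq F_{m,g}$ have type $\lambda$ and dimension at least $m/2-1$. Then $\lambda\neq0$, and $0<(\kappa,\lambda)\leq1$ by Proposition~\ref{prop:twisted}. That proposition also settles the case $m=2$.

As $G^g$ is semisimple, $\lambda$ is a vertex of the affine root arrangement. Every positive root is at most $\kappa$, except for a chain of five roots ending in $\theta\leq2\kappa$. Hence the dominant region $(\kappa,\lambda)\leq1$ is a gallery of six alcoves, with fourteen vertices. The nonzero ones are
\[
\varpi_j/c_j\quad(1\leq j\leq8),\qquad \varpi_j/(c_j-1)\quad(4\leq j\leq8).
\]
If $m=1$, then $(\kappa,\lambda)\leq1/2$ forces $\lambda=\varpi_8/2$. So $g$ is an odd involution and $\Gr_g^\lambda=\PP_g$, and Lemma~\ref{lem:S} gives the claim. Assume from now on that $m\geq3$.

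\emph{Case 1: $\lambda=\varpi_j/c_j$.} Here $\Gr_g^\lambda$ is the flag variety of $G^g$ attached to the affine node, with its minimal polarisation. For $j\geq2$ it is the projective space $\PP(U)$ of a factor of type $A$. For $j=1$ it is the quadric in $\PP(U)$, where $U$ is the standard module of $D_8$. Hence $\dim W\leq u-1$, where $u=\dim(U\otimes\Sym^m\CC^2)^{\widetilde\Gamma}$. We show that $u\leq(m-1)/2$, which excludes this case.

By Lemma~\ref{lem:S}, $U$ is multiplicity-free. For $m\leq5$ the module $\Sym^m\CC^2$ is irreducible, so $u\leq1$. Let $m\geq6$. If $U$ is irreducible, the eigenvalues of an element of order $5$ give $u\leq\lceil(m+1)/5\rceil$, which suffices. For the quadric, $u\leq(m+1+2i)/3$, where $i$ is the dimension of the invariants of degree $m$. This suffices too, as $i=0$ for $m<12$ and $i\leq1+m/60$ in general.

\emph{Case 2: $\lambda=\varpi_j/N$, where $N=c_j-1\geq2$ and $4\leq j\leq7$.} Here $g$ has order $N$, $(\kappa,\lambda)=1$ and $(\varpi_j,\varpi_j)=N(N+1)$. By Proposition~\ref{prop:twisted}, $\dim W=m/2-1$, and a general $f\in W$ has its image in $\Gr_g^\lambda$. Let $\g_a,\tau_a,s_a$, $|a|\leq N+1$, refer to its pullback, a map of degree $Nm$ to $\Gr^{\varpi_j}$. Then $\dim W\leq-\sum_{a>0}\lfloor a/N\rfloor\tau_{-a}$.

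For $0<b<N$, the $\g_a$ with $a\equiv b\pmod N$ filter a constant bundle without invariants, namely an eigenspace of $g$. Those with $a>0$ form a subbundle. Therefore
\[
t_b:=\sum_{a>0,\ a\equiv b}\tau_a=-\sum_{a<0,\ a\equiv b}\tau_a\ \geq0.
\]
Lemma~\ref{lem:num} gives
\[
2N=Nm-2N\dim W\geq\sum_{a>0}as_a+2\sum_{0<b<N}b\,t_{N-b},\qquad \sum_{a>0}as_a\geq2N.
\]
So $\sum as_a=2N$ and all $t_b$ vanish. That is, $\tau_{\pm1}=-\tau_{\pm(N+1)}$, and $\tau_{\pm b}=0$ for $1<b<N$. Together with $\sum a^2s_a=2N(N+1)$, this yields $s_N=s_{N+1}=1$ and $\tau_0=-1$. The bundle $\g_{-N-1}$ is globally generated, so $\tau_{-N-1}\leq0$. Hence $\tau_{N+1}\geq1$ and $\tau_1<0$.

Let $L$ be the Levi factor of $P_{\varpi_j}$. Our $L$-bundle lies in a component of dimension $\tau_0=-1$ of the smooth stack of equivariant $L$-bundles on $\PP^1$. An unstable Harder--Narasimhan stratum, with parabolic subalgebra $\mathfrak q$, has $H^1(\mathfrak q)=0$. Its dimension is $-\dim H^0(\mathfrak q)^\Gamma\leq-2$, because the Levi factor of $\mathfrak q$ has centre of dimension at least two. So the component contains a semistable bundle. For that bundle $\g_1$ is semistable of negative degree, whence $\tau_1\geq0$. This is a contradiction.

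\emph{Case 3: $\lambda=\theta$.} Here $g=e$ and $\dim W=m/2-1$, and a general member has its image in $\Gr^\theta$. Lemma~\ref{lem:num} gives $s_1+2s_2=2$ and $s_1+4s_2=4$, so $s_2=1$. The equivariant line bundle $\g_2$ has degree $-m$. Hence $m=2k$, and $\g_2$ is the $k$th power of the canonical bundle. By \eqref{eq:sa}, $s_2=1-\#\{r:r\mid k\}$, so $k$ is coprime to $30$.
\end{proof}

\subsection{The largest components}

\begin{proposition}\label{prop:unique}
Let $k>1$ be coprime to $30$. Then $F_{2k,e}$ has exactly one irreducible component $W_k$ of dimension $k-1$. For every $\iota$ in one of the two classes of odd involutions, $W_k$ contains a map into the affine Grassmannian of $A_\iota$.
\end{proposition}

\begin{proof}
By the computation in Case 3, the equivariant maps of degree $2k$ to $\Gr^\theta$ form a smooth variety of pure dimension $k-1$. Now $\Gr^\theta$ is a line bundle over $G/P\subset\PP(\g)$, where $P=P_\theta$. So it is enough to study the space $M$ of equivariant maps $\PP^1\to G/P$ of degree $2k$.

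We first show that $S$ permutes the components of $M$ transitively. Since $E_0$ is rigid, $[M/S]$ is open in the smooth stack of equivariant $P$-bundles on $\PP^1$. For $f\in M$, the line $f(y_r)$ lies in an eigenspace of $\sigma_r$ determined by $k$. This eigenspace is minuscule, so $G^{\sigma_r}$ is transitive on the points of $G/P$ in it. Thus all our $P$-bundles have the same isotropy types, and the same degree in $\pi_1(P)=\mathbb Z$. Each degenerates to its Levi bundle. By Steinberg's theorem and weak approximation, two such Levi bundles are isomorphic away from finitely many free orbits. They differ by a Hecke modification of total degree zero, which can be deformed to the trivial one. So $[M/S]$ is open in a single irreducible component, as required.

Next we construct points of $M$. Let $U$ be a $\widetilde\Gamma$-module of dimension at least two. Suppose that $U\otimes\OO(b)$ has a nonzero invariant section, and that the stabiliser of each point fixes a nonzero vector in its fibre. Then a general invariant section vanishes nowhere. Indeed, no nonzero section vanishes on an orbit of size greater than $b$, while on a smaller orbit, or one of size $b$, evaluation maps onto the invariants of the fibre.

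The two $2$-dimensional irreducible modules occur in $\Sym^b\CC^2$ for $b=1,11,19,29$ and $b=7,13,17,23$ respectively, and there is an invariant of degree $30$. The condition on the fibres holds when $b$ is coprime to $6$ and $b\equiv\pm1$, respectively $\pm3\pmod{10}$. So for $\iota$ in one class of odd involutions there is an equivariant map $\PP^1\to\PP_\iota$ of degree $k$. As $\PP_\iota$ is a conic in $G/P$, this is a point of $M$. It is fixed by $C_S(\iota)$, a maximal subgroup of $S$ of order $48$.

Let $g\in S$ have order $5$. Then $G^g$ has type $2A_4$, and both standard modules restrict to $U=\Sym^4\CC^2$. An eigenspace $U\otimes\Lambda^2U$ of $g$ gives a Segre--Pl\"ucker embedding $\PP(U)\times\operatorname{Grass}(2,U)\subset G/P$. The tangent lines to the rational normal quartic give an equivariant map of degree $6$ to the second factor. The module $U$ occurs in degrees $4,8,12$, there is an invariant of degree $12$, and every $r$th root of unity is an eigenvalue of $\sigma_r$ on $U$. Since $4\mid2k-6$, there is an equivariant map of degree $2k-6$ to $\PP(U)$. We obtain a point of $M$ fixed by $g$.

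The stabiliser of a component of $M$ therefore contains a conjugate of $C_S(\iota)$ and an element of order $5$. It equals $S$, so $M$ is irreducible.
\end{proof}

\section{Higher-degree relations}

In this section we count the minimal relations of the Nichols algebra.

\subsection{Relations and perverse sheaves}
Let $V$ be the Yetter--Drinfeld module with basis $x_\iota$ indexed by the transpositions, where $x_\iota$ has group degree $\iota$ and $g.x_\iota=\operatorname{sgn}(g)x_{g\iota g^{-1}}$. It is a twist of $V_6$ by a group $2$-cocycle \cite{Ven12}. Twisting preserves the Hilbert series of a Nichols algebra and of its quadratic cover, so we may prove \eqref{eq:hilb} for $V$. Put $B=\mathcal B(V)$.

We use the following form of \cite[Theorems~3.3.1 and~3.3.3]{KS20}. To each graded Hopf quotient $A$ of $T(V)$ with $A_1=V$ there is attached, functorially, a perverse sheaf $L_m(A)$ on $\Sym^m\Aone$ with an action of $S$. It is constructible for the stratification by multiplicities. Its stalk at $\sum m_iz_i$ has cohomology $\bigotimes_i\Tor^A_*(\CC,\CC)_{m_i}$, with $\Tor_j$ in degree $-j$. On reduced divisors it is the local system $V^{\otimes m}$, on which braid generators act by minus the braiding. Finally, $\IC_m:=L_m(B)$ is the intermediate extension of this local system.

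For our $V$, this is the local system of the Hurwitz action on $m$-tuples of transpositions. For even $m$, the group $S$ acts on it by conjugation of tuples. For odd $m$, we twist the action by the sign so that the same holds. Put
\[
K_m=R\varphi_!\CC[m].
\]
By \eqref{eq:fibre} and Proposition~\ref{prop:class}, $X_m$ restricts to the Hurwitz cover over reduced divisors, so $K_m$ and $\IC_m$ agree there. Moreover,
\begin{equation}\label{eq:small}
\text{the stalk of $K_m$ at $\textstyle\sum m_iz_i$ lies in degrees at most $-\textstyle\sum_i\min(m_i,2)$.}
\end{equation}
However, $\varphi$ need not be proper, and we have to account for the boundary.

\begin{lemma}\label{lem:proper}
The map $\overline X_m\to\Sym^m\Aone$ is proper.
\end{lemma}

\begin{proof}
The spaces $F_{m',g}$ are of finite type, and so are the spaces of based rational curves of given degree in $\Gr$ \cite{BFG06}. Stability bounds the number of components of $C$. Stratifying by multiplicities and by the shape of $C$, we see that $\overline X_m$ is of finite type.

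Take an object over the fraction field of a complete discrete valuation ring $R$, whose divisor extends to $D\subset\Aone_R$. After a finite extension of $R$, its framed $S$-torsor extends uniquely to $\Sigma_R\setminus D$, by Abhyankar's lemma and purity. The induced $G$-bundle extends across the generic fibre of $D$, using any point of $C$. It then extends to $\Sigma_R$, since $G$-bundles extend across closed points of a regular surface. Its extensions therefore form an ind-projective Beilinson--Drinfeld Grassmannian $\mathcal G$ over $R$, with an action of $\Gamma$. Our object is an equivariant stable map to the generic fibre of $\PP^1\times\mathcal G$. Stable reduction gives a unique limit, which is equivariant by uniqueness.
\end{proof}

\subsection{The boundary}
In any bounded range of degrees, we spread out and pass to a finite field $\mathbb F_q$ of large characteristic, as in \cite[\S6]{BBD82}. We give $K_m$ and $\IC_m$ the Tate twist $(m/2)$, so that $\IC_m$ has weight zero.

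Let $\mathcal K$ be the product over $m$ of the Grothendieck groups of mixed complexes on $\Sym^m\Aone$ with an action of $S$. A class is determined by the traces of Frobenius, composed with elements of $S$, over all finite extensions. Addition of divisors makes $\mathcal K$ a commutative ring. Addition is a finite map, so Verdier duality $\mathbb D$ is a ring automorphism. Write $K=\sum[K_m]$ and $\IC=\sum[\IC_m]$.

Let $\Exp(q^at^b)\in\mathcal K$ be the class, with trivial action, whose trace is $q^{a\deg D}$ at divisors $bD$ and zero elsewhere. This extends to an injective homomorphism $\Exp:t\,\mathbb Z[q^{\pm1}][[t]]\to\mathcal K^\times$. Since symmetric powers of $\Aone$ are smooth,
\[
\mathbb D\Exp(u)=\Exp(u^*),\qquad\text{where}\quad u^*(q,t)=q^{-1}u(q^{-1},t).
\]

We now allow $r=1$, with $\sigma_1=e$ and $\rho_1=\rho$. Let $\sigma_r$ act on a projective $\xi$-line by a primitive $r$th root of unity $\zeta$. Consider $\sigma_r$-equivariant $G$-bundles on $\PP^1_z\times\PP^1_\xi$, identified along $z=\infty$ and $\xi=\infty$ with the trivial bundle on which $\sigma_r$ acts through $G$. Such a bundle is a collection of equivariant based maps $f_i:\PP^1_\xi\to\Gr$ placed at points $z_i\in\Aone$. Assign to it the divisor $D=\frac{60}r\sum(\deg f_i)z_i$. Let $\Phi_r(D)$ be $q^{-\deg D/2}$ times the number of bundles with divisor $D$.

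Let $\operatorname{ch}_{r,j}(q)$ be the trace of $q^{\rho_r}$ on the $\zeta^j$-eigenspace of $\sigma_r$ in $\g$. Put $\epsilon(q)=\sum q^{e_i}$, where $e_i=1,7,11,13,17,19,23,29$ are the exponents of $E_8$.

\begin{lemma}\label{lem:GK}
We have $\Phi_r=\Exp(u_r)$, where
\[
u_r=(1-q^{-1})\sum_{j\geq1}\Big(\operatorname{ch}_{r,j}(q)\,t^{60j/r}-\epsilon(q^{-1})\,t^{60j}\Big).
\]
\end{lemma}

\begin{proof}
Both sides are Euler products over the closed points of $\Aone$, with local factors depending only on the residue field. By induction on the degree, it suffices to compare their sums over all divisors of each degree, for all $q$.

Use the $\sigma_r$-twisted loop realisation of the affine algebra of $E_8$. Viewed as a family over the $z$-line, a bundle with $\sum\deg f_i=j$ is a based map of degree $j$ to Kashiwara's partial flag scheme with Levi factor of type $G^{\sigma_r}$; compare \cite{BFG06}. For $j>0$, the roots with coefficient $j$ at the omitted node are the weights of the corresponding eigenspace.

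Let $M^\gamma$ be the space of based maps of degree $\gamma$ to the full flag scheme, and let $|\gamma|$ be the height. The affine Gindikin--Karpelevich formula \cite{BFK12,BGKP14} counts the maps concentrated at one point. Its Euler product over $\Aone$ is
\begin{equation}\label{eq:GK}
\sum_\gamma\#M^\gamma(\mathbb F_q)\,q^{-|\gamma|}e^\gamma
=\prod_{\alpha>0}\Big(\frac{1-e^\alpha}{1-qe^\alpha}\Big)^{\operatorname{mult}\alpha}
\prod_{j\geq1}\prod_{i=1}^8\frac{1-q^{1-e_i}e^{j\delta}}{1-q^{-e_i}e^{j\delta}}.
\end{equation}
If $\gamma$ has coefficient $j$ at the omitted node, then $|\gamma|=(\rho_r,\gamma)+30j/r$, as one checks on $\delta$ and on the simple roots of the Levi factor.

Substitute $e^\gamma=t^{60j/r}q^{-(\nu,\gamma)}$. The lifts of a given map of degree $j$ to the full flag scheme contribute $q^{-30j/r}t^{60j/r}\sum q^{-(\rho_r+\nu,\gamma)}$. The sum runs over the Borel reductions of its Levi bundle with a prescribed value at $\infty$. It is a Borel Eisenstein series, convergent when $\nu-\rho_r$ is strictly dominant. Its leading term at $\nu=\rho_r$ is a nonzero constant, independent of the bundle \cite{Har74}. Divide \eqref{eq:GK} by its part with $j=0$ and let $\nu\to\rho_r$. The left side becomes $\sum_D\Phi_r(D)t^{\deg D}$, and the right side becomes the same sum for $\Exp(u_r)$.
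\end{proof}

\begin{proposition}\label{prop:dual}
We have $\mathbb DK=K\Exp(u)$, where $u=(2-q^{-1})u_1-u_2-u_3-u_5$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:smooth} and~\ref{lem:proper}, $\overline X_m$ is a smooth relative compactification of $X_m$ with normal crossing boundary. So the trace of $\mathbb DK_m$ at $D$ is $(-q^{-1/2})^m$ times a weighted count of the points of $\overline X_m$ above $D$. A point has weight $|\mathrm{Aut}|^{-1}\prod(1-q^b)$, where $b$ runs over the sizes of the Frobenius orbits of boundary branches through it.

A point consists of its restriction to the main component and a configuration of trees. The count of the trees depends only on the restrictions of the main bundle to formal discs in $\Aone\times\{y\}$, for the points of attachment $y$. These restrictions are trivial by Lang's theorem. The same holds after twisting Frobenius by an element of $S$.

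Let $\Lambda_r$ be the weighted count, normalised by $q^{-\deg D/2}$, of the trees attached along one orbit with stabiliser of order $r$. We include the empty tree. For a curve $Q$, let $\Lambda_1^Q$ be the Euler product of $\Lambda_1$ over the closed points of $Q$. Then
\[
\mathbb DK=K\,\Lambda_1^{\PP^1\setminus\{0,1,\infty\}}\Lambda_2\Lambda_3\Lambda_5.
\]
Decompose a nonempty tree into its first component and the subtrees attached to it. Choose a coordinate $\xi$ on that component, with the attaching node at $\infty$. There are $q(q-1)$ choices if $r=1$, and $q-1$ linearising choices if $r>1$. Removing the unstable configurations, we get
\begin{align*}
\Lambda_1&=1+\frac{1-q}{q(q-1)}\Big(\Phi_1\Lambda_1^{\Aone}-1-q(\Lambda_1-1)\Big),\\
\Lambda_r&=1+\frac{1-q}{q-1}\Big(\Phi_r\Lambda_1^{\mathbb G_m}\Lambda_r-\Lambda_r\Big)\qquad(r>1).
\end{align*}
That is, $\Phi_1\Lambda_1^{\Aone}=1$ and $\Phi_r\Lambda_1^{\mathbb G_m}\Lambda_r=1$. These equations determine the $\Lambda_r$ by induction on the degree. We have $\Exp(v)^Q=\Exp(\#Q(\mathbb F_q)\,v)$ for the three curves in question. Hence
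\[
\Lambda_1=\Exp(-q^{-1}u_1),\qquad\Lambda_r=\Exp\big((1-q^{-1})u_1-u_r\big),
\]
and the formula follows.
\end{proof}

\subsection{The degrees of the relations}

\begin{proposition}\label{prop:tor}
For $m\geq3$, the space $\Tor_2^B(\CC,\CC)_m$ is zero if $m\notin\mathcal R$. If $m\in\mathcal R$, it is one-dimensional, $S$-invariant and of group degree $e$.
\end{proposition}

\begin{proof}
As $\mathbb D^2=1$, we have $u^*=-u$. So $u=v-v^*$, where $v$ is the part of $u$ with negative powers of $q$. Hence $K\Exp(v)$ is self-dual. We claim that
\begin{equation}\label{eq:IC}
\IC=K\Exp(v).
\end{equation}
We argue as in the characterisation of Kazhdan--Lusztig bases. The difference is self-dual and vanishes on reduced divisors. At a divisor with $s$ distinct points, $\Exp(v)$ has weights at most $-2s$. By \eqref{eq:small}, the difference therefore has weights less than $-s$ at such a divisor. Suppose it is nonzero. On a smooth open part of a component of its support, of dimension $b$, it is a nonzero virtual local system with weights less than $-b$. Its dual has weights greater than $-b$ there, a contradiction.

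Dilations contract $\Sym^m\Aone$ to $m\cdot0$, so the stalk of $\IC_m$ at this point is pure. Thus $\Tor_2^B(\CC,\CC)_m$ is the part of weight $-2$ of the right side of \eqref{eq:IC} at $m\cdot0$. Products of two terms of positive degree have weights at most $-3$, so there are just two contributions.

The first comes from $K_m$. It is the permutation module on the components of dimension $m/2-1$ of $\coprod_gF_{m,g}$. By Propositions~\ref{prop:class} and~\ref{prop:unique}, there is one such component if $m=2k$ with $\gcd(k,30)=1$, and none otherwise.

The second is the coefficient of $q^{-1}t^m$ in $u$, with trivial action. The principal $\mathfrak{sl}_2$ of $G^{\sigma_r}$ is distinguished in $\g$, so it has no invariants there. Hence $q^0$ and $q^{-1}$ have the same coefficient in $\operatorname{ch}_{r,j}$, and the coefficient of $q^{-1}$ in each $u_r$ is $-\sum_jt^{60j}$. Also $u_1=(\epsilon(q)-\epsilon(q^{-1}))\sum_jt^{60j}$ has no term in $q^0$. So the coefficient of $q^{-1}$ in $u$ is $(-2+3)\sum_jt^{60j}$.

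Finally, a one-dimensional Yetter--Drinfeld module has central group degree, which must be $e$.
\end{proof}

\section{Central elements}

It remains to pass from the relations of $B$ to the structure of its quadratic cover. The main point is that each new relation is central.

\subsection{Sheaves in odd degree}
Let $Z_1\subset\Sym^m\Aone$ be the small diagonal, and let $Z_2$ be the set of divisors $(m-1)z+z'$.

\begin{lemma}\label{lem:odd}
For odd $m>1$, no perverse cohomology sheaf of $K_m$ has a composition factor supported on $Z_1$.
\end{lemma}

\begin{proof}
Call a simple perverse sheaf \emph{thin} if its support has dimension at most one. Direct image along a finite map takes a simple perverse sheaf to one whose composition factors all have supports of the same dimension. Now $K=\IC\Exp(-v)$, and $\Exp(-v)$ is built from translation invariant sheaves in even degrees. Since $m>1$ is odd, no thin sheaf occurs in the class $[K_m]$. We must rule out cancellation.

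Stratify $\overline X_m\setminus X_m$ by the degree $m'$ on the main component and by the orbit types of the points of attachment. The trees have positive even degree $m''=m-m'$, so $m'>0$. A stratum maps to $X_{m'}\times Q\times\Sym^{m''}\Aone$, where $Q$ parametrises the points of attachment. By \cite{DS95}, bundles on $\Aone$ for a semisimple group are trivial \'etale locally on the parameter space. So, \'etale locally on $X_{m'}\times Q$, the stratum is a product with a fixed space of trees, on which translations act.

It follows that the direct image with compact supports of the constant sheaf is pulled back from the quotient of $\Sym^{m''}\Aone$ by translations. By base change, this remains true on $\Sym^{m'}\Aone\times\Sym^{m''}\Aone$. There the complex is also invariant under simultaneous translations, so it has no thin composition factor. Hence the direct image of the constant sheaf of the boundary to $\Sym^m\Aone$ has none.

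Let $\overline K_m$ be the analogue of $K_m$ for $\overline X_m$. We have shown that no thin sheaf occurs in its class. By Lemma~\ref{lem:proper} it is pure, so its different perverse cohomology sheaves have different weights and cannot cancel. Thus $\overline K_m$ has no thin composition factor, and neither has $K_m$.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $d\in\mathcal R$ and $m=d+1$. The generisation map of the sheaf $\mathcal H^{-3}(K_m)$ from $Z_1$ to $Z_2\setminus Z_1$ is surjective.
\end{lemma}

\begin{proof}
The stalks are the groups $H_c^{d-2}$ of the fibres of $\varphi$. If $60\mid d$, the target is zero by Proposition~\ref{prop:class}. Otherwise write $d=2k$, and consider the fibres over the divisors $d\cdot0+\varepsilon$. They have dimension at most $k-1$. For $\varepsilon\neq0$, the components of this dimension are $W_k\times F_{1,\iota}$, one for each transposition $\iota$. They are distinguished by the monodromy at $\infty$, which is locally constant on $X_m$. So we may fix $\iota$.

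Let $\mathcal W$ be the closure of this family of components. It is flat over the $\varepsilon$-line. By Proposition~\ref{prop:unique}, $W_k$ contains an $A_{\iota'}$-bundle for some odd involution $\iota'\neq\iota$ commuting with $\iota$. The point $F_{1,\iota}$ is an $A_\iota$-bundle. Translate the latter by $\varepsilon$ and induce from $A_{\iota'}\times A_\iota$ to $G$, as Lemma~\ref{lem:S} allows. This gives a point of $\mathcal W$ for every $\varepsilon$, so $\mathcal W_0$ is nonempty.

The trace map of a flat family is compatible with generisation and is nonzero on nonempty fibres. Hence $H_c^{2k-2}(\mathcal W_0)$ maps onto the line $H_c^{2k-2}(\mathcal W_\varepsilon)$. Restriction from the whole central fibre to $\mathcal W_0$ is surjective in this top degree, which completes the proof.
\end{proof}

\subsection{Centrality}
For $d\in\mathcal R$, let $A$ be the quotient of $T(V)$ by the relations of $B$ of degree less than $d$, and let $I=\ker(A\to B)$. By Proposition~\ref{prop:tor}, $I_d$ is spanned by an $S$-invariant element $p$ of group degree $e$. It is primitive, since $I$ is a Hopf ideal vanishing in lower degrees.

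\begin{proposition}\label{prop:central}
The element $p$ is central in $A$.
\end{proposition}

\begin{proof}
Suppose not. As $V$ is simple, $[x,p]\neq0$ for all nonzero $x\in V$. These commutators are primitive of degree $m=d+1$. Put $\mathcal E=L_m(A)$. Our algebras are generated in degree one, so the stalk formula shows that their sheaves $L_m$ have no nonzero quotient supported on nonreduced divisors. Hence the map $\mathcal E\to L_m(A/([V,p]))$ is surjective. It is an isomorphism off $Z_1$, and it changes the Euler characteristic of the stalk on $Z_1$. So $\mathcal E$ has a composition factor supported on $Z_1$.

Similarly, there is an exact sequence
\[
0\longrightarrow\mathcal N\longrightarrow\mathcal E\longrightarrow\IC_m\longrightarrow0,
\]
with $\mathcal N$ supported on $Z_2$. In degree $m$, the kernel of the map between the bar complexes of $A$ and $B$ is
\[
(V\otimes p)\oplus(p\otimes V)\longrightarrow I_m.
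\]
This map is onto because $m\notin\mathcal R$. It is also injective: if $xp=px'$, then the coproduct gives $x=x'$, and hence $x=0$. Thus $\mathcal N$ has zero stalk on $Z_1$. So $\mathcal N=\mathcal L[2]$, where $\mathcal L$ is a local system on $Z_2\setminus Z_1$ extended by zero.

By \eqref{eq:small}, the identity over reduced divisors extends to a morphism $K_m\to\IC_m$. The obstruction to lifting it to $\mathcal E$ is a morphism $K_m|_{Z_2}\to\mathcal L[3]$. By Proposition~\ref{prop:class}, $K_m|_{Z_2}$ lies in degrees at most $-3$. The obstruction is therefore a map of sheaves $\mathcal H^{-3}(K_m)|_{Z_2}\to\mathcal L$. It vanishes on $Z_1$, and so it vanishes everywhere by Lemma~\ref{lem:gen}.

We obtain a map ${}^p\mathcal H^0(K_m)\to\mathcal E$. It is an isomorphism over reduced divisors, and hence surjective. So ${}^p\mathcal H^0(K_m)$ has a composition factor supported on $Z_1$, contrary to Lemma~\ref{lem:odd}.
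\end{proof}

\begin{corollary}\label{cor:hilb}
The identity \eqref{eq:hilb} holds.
\end{corollary}

\begin{proof}
As in \cite{Zha26}, the binomial formula for $\Delta(p^j)$ shows that $\CC[p]$ is a polynomial Hopf subalgebra of $A$. A connected graded braided Hopf algebra is free over its graded left coideal subalgebras \cite{HS20}. Since $p$ is central, $H_{A/(p)}=(1-t^d)H_A$. Start with the quadratic cover of $B$ and apply this to the elements of $\mathcal R$ in increasing order.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Put $A=\FK_6$ and $\mathcal Z=\{a\in A:(\mathrm{id}\otimes\pi_6)\Delta(a)=a\otimes1\}$. This is a graded left coideal subalgebra and a Yetter--Drinfeld submodule. We have $A\cong\mathcal Z\otimes\mathcal B(V_6)$ as left $\mathcal Z$-modules, and $\ker\pi_6=\mathcal Z_+A$ \cite{HS20}. By Corollary~\ref{cor:hilb},
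\[
H_{\mathcal Z}(t)=\prod_{d\in\mathcal R}(1-t^d)^{-1}.
\]
In particular, $\mathcal Z$ vanishes in odd degrees.

Let $0\neq a\in\mathcal Z$ be homogeneous, of group degree $h$. Since $\Delta(a)\in A\otimes\mathcal Z$, its components in $A_1\otimes A$ and $A\otimes A_1$ vanish. Let $x=x_{ij}$ and $g=(ij)$. The element $xa-(g.a)x$ lies in $\mathcal Z$ and has odd degree, so it is zero. The component of its coproduct in $A_1\otimes A$ gives
\[
x\otimes a=(ghg^{-1}).x\otimes g.a.
\]
Hence $h$ commutes with every transposition. So $h=e$, then $g.a=a$, and finally $xa=ax$. Thus $\mathcal Z$ is central, invariant and of group degree $e$.

An element of positive degree in a Nichols algebra is determined by the component of its coproduct whose first factor has degree one. By coassociativity, $(\pi_6\otimes\mathrm{id})\Delta(a)=1\otimes a$. The elements satisfying this equation form a right coideal with the same Hilbert series as $\mathcal Z$. It therefore equals $\mathcal Z$, and $\mathcal Z$ is a Hopf subalgebra.

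Thus $\mathcal Z$ is an ordinary connected graded commutative Hopf algebra over $\CC$, and so a polynomial algebra. Its Hilbert series shows that it has one generator $p_d$ for each $d\in\mathcal R$. By freeness, $\mathcal Z_+A/\mathcal Z_+A_+\cong\mathcal Z_+/\mathcal Z_+^2$, so the $p_d$ generate $\ker\pi_6$ minimally.

Write the component of $\Delta(a)$ in $A\otimes A_1$ as $\sum_{i<j}\partial_{ij}(a)\otimes x_{ij}$. For $j\leq5$, the skew derivation $\partial_{ij}$ kills $\mathcal C_5$, so it acts on $\mathcal C_5\otimes\FK_5$ through the second factor. As $\FK_5$ is a Nichols algebra, the common kernel of these maps is $\mathcal C_5$. Hence $\mathcal Z\subseteq\mathcal C_5$. This proves (1) and (2).

A primitive element of degree greater than one is killed by $\pi_6$, and so lies in $\mathcal Z$. The graded dual of $\mathcal Z$ is the enveloping algebra of a Lie algebra $\mathfrak n=\bigoplus_{d\in\mathcal R}\mathfrak n_d$, with $\dim\mathfrak n_d=1$. The primitive elements of $\mathcal Z$ are dual to $\mathfrak n/[\mathfrak n,\mathfrak n]$. None of the eight degrees listed in (3) is a sum of two elements of $\mathcal R$, and (3) follows.
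\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
By Theorem~\ref{thm:main1}(2), the ideals of $\FK_6$ generated by initial segments of the sequence $(p_d)$ form a strictly ascending chain. For $n\geq6$, killing the generators with an index greater than $6$ retracts $\FK_n$ onto $\FK_6$. So $\mathcal Z$ embeds in $\FK_n$, and the chain lifts to $\FK_n$. For $n\leq5$ the algebra is finite-dimensional.
\end{proof}

\end{document}
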